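\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\FL}{\mathbf L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sd}{\mathsf d}
\newcommand{\bu}{\mathbf u}
\newcommand{\lv}{\langle v\rangle}

\begin{document}

\title[Thermal boundary layer with large data]{Thermal boundary layer of the Boltzmann equation with diffusive reflection in half-space: large data and arbitrary temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

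\begin{abstract}
We consider planar flows of a hard sphere gas in a half-space with a diffusively reflecting wall and zero far-field Mach number. The ratio of the far-field temperature to the wall temperature is arbitrary, and the initial datum only has finite relative entropy. We prove that every renormalized solution obeying the mass, momentum and entropy balances converges, as $t\to\infty$, to a self-similar thermal layer of width $\sqrt t$. This follows from a derivation of the nonlinear Fourier law from such solutions, for all times and for temperature variations of any size.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study a gas whose state depends only on the distance $x$ from a plane wall:
\begin{equation}\label{BE}
\pa_tF+v_3\pa_xF=\frac1\e Q(F,F),\qquad t>0,\quad (x,v)\in\R_+\times\R^3 .
\end{equation}
Here $0<\e\le1$, and $Q$ is the hard sphere operator
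\[
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|(F'F'_*-FF_*)\,d\sigma dv_*=Q_+(F,F)-\nu F,
\]
where $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$ and $d\sigma$ is the uniform probability measure. Put
\[
\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2},\qquad M_\theta(v)=\theta^{-5/2}\mu(v/\sqrt\theta).
\]
Thus $M_\theta$ is the Maxwellian at rest with temperature $\theta$ and pressure $1$. We impose
\begin{equation}\label{BC}
F(t,0,v)|_{v_3>0}=\sqrt{2\pi}\,\mu(v)\int_{v_{*3}<0}F(t,0,v_*)|v_{*3}|\,dv_*,\qquad F|_{x=\infty}=M_{\theta_\infty}.
\end{equation}
The wall temperature and the far-field pressure have been scaled to $1$. The number $\theta_\infty>0$ is arbitrary.

The steady half-space problem is well understood near equilibrium; see \cite{BCN,UYY}. For diffusive reflection and zero Mach number, Huang--Wang \cite{HW} constructed small nonlinear Knudsen layers and showed that the far-field state is determined by the other data. Thus $\theta_\infty$ cannot be prescribed in that theory. If it is prescribed, one expects the mismatch to be carried by an unsteady layer governed by heat conduction. This is the classical problem of a sudden change of wall temperature, studied by linearization in \cite{So,Kuo} and numerically in \cite{ASNS}.

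The nonlinear results known to us are perturbative. Chen--Chen--Duan \cite{CCD} treat the three-dimensional half-space at zero Mach number near a global Maxwellian. On the line, Huang--Xin--Yang \cite{HXY} prove stability of weak viscous contact waves under small perturbations. Diffusive limits with a nonconstant limiting temperature were derived formally in \cite{BLUY}, and justified in \cite{HWWY,EGMW} for solutions close to an expansion with small temperature variation. For the renormalized solutions of DiPerna--Lions \cite{DL}, heat conduction has been derived for infinitesimal fluctuations of a global Maxwellian \cite{GSR,JM}. The aim of this paper is to remove, for planar flows, the smallness of both the data and the temperature variation.

\smallskip
For a density $F$, let $\rho=\int F\,dv$, $j=\int v_3F\,dv$, and
\[
h(F|M)=\int\Big(F\log\frac FM-F+M\Big)dv,\qquad H(F|M)=\int_0^\infty h(F|M)\,dx,
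\]
\[
D=\frac14\int(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,d\pi,\qquad d\pi=|v-v_*|\,d\sigma dv_*dv .
\]
The mass coordinate is $m(t,x)=\int_0^x\rho\,dx'$. A \emph{weight} is a smooth function $\Theta(m)>0$ that equals $1$ near $m=0$ and $\theta_\infty$ for large $m$. Its free energy is
\[
\cF_\Theta(t)=\int_0^\infty\Theta(m)\,h(F|M_{\Theta(m)})\,dx .
\]
Fix a monotone weight $\Theta_1$ which varies only on $[1,2]$, and put $\Theta_\ell(m)=\Theta_1(m/\ell)$.

\begin{definition}\label{def}
An entropy solution is a renormalized solution $F\ge0$ of \eqref{BE} whose trace satisfies the wall condition in \eqref{BC}, and which has the following properties for all $T,R<\infty$.
\begin{itemize}
\item[(i)] $F\in C([0,T];L^1((0,R)\times\R^3))$, $H(F|M_{\theta_\infty})$ is bounded on $[0,T]$, and $D\in L^1((0,T)\times\R_+)$.
\item[(ii)] Mass is conserved, with no flux through the wall: $\pa_tm=-j$.
\item[(iii)] $\pa_tj+\pa_x(\int v_3^2F\,dv+\fm)=0$ in distributions, for nonnegative measures $\fm(t)$ on $\R_+$ whose mass $|\fm(t)|$ is bounded on $[0,T]$.
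\item[(iv)] For a.e.\ $t$,
\[
\liminf_{\ell\to\infty}\big\{\cF_{\Theta_\ell}(t)-\cF_{\Theta_\ell}(0)\big\}+\tfrac12|\fm(t)|+\frac1\e\int_0^t\!\!\int D\,dxdt\le0 .
\]
\end{itemize}
\end{definition}

The measure $\fm$ is the defect measure of Lions--Masmoudi \cite{LM}. Condition (iv) is the $H$-theorem relative to the wall Maxwellian, with the divergent part at infinity subtracted. If $\theta_\infty=1$, it is the usual entropy inequality. Local conservation of energy is not assumed, and uniqueness in this class is not known. Our main result is the following.

\begin{theorem}\label{thm1}
Let $\e=1$, $\theta_\infty>0$, and let $F_0\ge0$ satisfy $H(F_0|M_{\theta_\infty})<\infty$. A global entropy solution with datum $F_0$ exists. Every such solution satisfies
\begin{equation}\label{main}
\lim_{t\to\infty}\frac1{\sqrt t}\,H\big(F(t)\,\big|\,M_{\bar\theta(x/\sqrt t)}\big)=0 .
\end{equation}
The profile $\bar\theta$ is given by $\bar\theta(\int_0^y\vartheta)=\vartheta(y)$, where
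\begin{equation}\label{ode}
\kappa(\vartheta^{-1/2}\vartheta')'+\tfrac54y\vartheta'=0,\qquad\vartheta(0)=1,\quad\vartheta(\infty)=\theta_\infty,
\end{equation}
and $\kappa>0$ is the Chapman--Enskog constant \eqref{kappa}. Moreover, for every $R$,
\begin{equation}\label{wall}
\lim_{t\to\infty}\frac1t\int_0^t\!\int_0^R\!\!\int_{|v|<R}\min\{|F-\mu|,1\}\,dvdxdt=0 .
\end{equation}
\end{theorem}

\begin{remark}
If $\theta_\infty\ne1$, the layer has relative entropy $c\sqrt t$ with respect to the far field, so \eqref{main} identifies the leading term of $F$. It implies $F(t,\sqrt t\,x,v)\to M_{\bar\theta(x)}(v)$ in $L^1((0,R)\times\R^3)$. By \eqref{wall}, the state selected near the wall is the unforced steady solution of \cite{HW} whose pressure is the far-field pressure. We obtain no rate of convergence, and we do not treat moving walls.
\end{remark}

Theorem \ref{thm1} follows by scaling from a hydrodynamic limit. Let $\theta_0(m)$ be measurable and bounded between positive constants, with $\theta_0-\theta_\infty\in L^2(\R_+)$. Let $\theta$ be the weak solution of
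\begin{equation}\label{heat}
\tfrac52\pa_t\theta=\kappa\,\pa_m(\theta^{-1/2}\pa_m\theta),\qquad\theta(t,0)=1,\quad\theta(0,m)=\theta_0(m)
\end{equation}
described in Appendix \ref{APP}. This is Fourier's law with conductivity $\kappa\sqrt\theta$ at constant pressure, written in the mass coordinate. Define
\[
\bar M(t,x,v)=M_{\theta(t,m)}(v),\qquad\text{where }x=\int_0^m\theta(t,m')\,dm' .
\]

\begin{theorem}\label{thm2}
Let $F^\e$ be entropy solutions such that $H(F^\e(0)|\bar M(0))\to0$ as $\e\to0$. Then
\[
H\big(F^\e(t/\e)\,\big|\,\bar M(t)\big)\to0\qquad\text{for every }t>0 .
\]
\end{theorem}

No rate is required initially, and $\theta_0$ need not be continuous or compatible with the wall. The last point is essential, because Theorem \ref{thm1} is the case $\theta_0\equiv\theta_\infty$.

\smallskip
We describe the proof. The heat flux of a renormalized solution is not known to be integrable, so we work with the entropy flux. In the mass coordinate it is controlled by $D$ and by the collision rate $N=\int\nu F\,dv$. We bound $N$ with an interaction functional of the kind introduced by Bony \cite{Bo} and used for the Boltzmann equation in \cite{Ce,BCP}. This gives an exact local entropy balance, and bounds that are uniform on the diffusive time scale. The functional $\cF_\Theta$ is a kinetic form of the ballistic free energy used in \cite{CF}.

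These bounds allow sound waves of order one, and excluding them is the main step. On the acoustic time scale the limit is an Euler flow whose entropy depends only on $m$. We show that this flow has Sobolev regularity and contains no vacuum. The wall fixes both its velocity and its temperature, and hence its pressure. An energy estimate in which $m$ plays the role of time then forces the gas to be at rest on average. Damping of \emph{linear} sound waves by a wall was proved in \cite{DGLM,JM} by constructing boundary layers.

The limit on the diffusive scale satisfies an entropy inequality and a total energy inequality, as in the formulation of Feireisl--Novotn\'y \cite{FN}. We show that both must be equalities, which gives \eqref{heat}.

Section 2 proves Theorem \ref{thm2}, and Section 3 proves Theorem \ref{thm1}. Known results are collected in Appendix \ref{APP}.

\smallskip
\noindent\textbf{Notation.} Constants may depend on $\theta_\infty$. We write $\cT=\pa_t+v_3\pa_x$, $\lv=(1+|v|^2)^{1/2}$ and $\|k\|_*^2=\int\lv k^2dv$. The product in $L^2_v$ is $(\cdot,\cdot)$. ``Locally'' means on compact subsets of $\{t\ge0,x>0\}$ or $\{t\ge0,m>0\}$, and globally in $v$. Put $\FL k=-\mu^{-1/2}\{Q(\mu,\sqrt\mu k)+Q(\sqrt\mu k,\mu)\}$ and
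\begin{equation}\label{kappa}
\cB=\tfrac12v_3(|v|^2-5)\sqrt\mu,\qquad\kappa=(\cB,\FL^{-1}\cB).
\end{equation}
Where $\rho>0$, let $\tau=1/\rho$, let $\bu=(\bu_\parallel,u)$ be the mean velocity, and put
\[
s=-\tau\int F\log F\,dv-\tfrac32\log(2\pi e),\qquad J=\int(\rho v_3-j)F\log F\,dv .
\]
We also regard these quantities as functions of $(t,m)$, with $dm=\rho\,dx$.

\section{The diffusive limit}

\subsection{Estimates by the entropy production}

In this subsection densities depend only on $v$. We call $f\ge0$ \emph{normalized} if it has the same mass, mean and collision rate $N$ as $\mu$. If $0<\int\lv F<\infty$, then
\[
\hat F(z)=\tau r^3F(\bu+rz),\qquad r=\frac{N(F)}{N(\mu)\rho^2},
\]
is normalized, and $D(F)=\rho^2rD(\hat F)$. For a Maxwellian, $r^2$ is the temperature. For normalized $f$, Jensen's inequality and the triangle inequality give $\int\lv f\le C$ and $\nu\simeq\lv$.

Write $a=ff_*$ and $b=f'f'_*$. For any density, $\int(\sqrt b-\sqrt a)^2d\pi\le D$. Since $|b-a|\le(\sqrt b-\sqrt a)^2+2\sqrt a\,|\sqrt b-\sqrt a|$, we get
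\begin{equation}\label{Qb}
\int|\varphi Q(f,f)|\,dv\le D+2\Big(D\int\varphi^2\nu f\,dv\Big)^{1/2}\qquad\text{if }|\varphi|\le1 .
\end{equation}

\begin{lemma}\label{lem1}
Let $f$ be normalized, $E\subset\R^3$ and $0<\eta\le1$. Then
\begin{gather}
\int_E\lv f\,(|\log f|+\log\lv)\,dv\le C\Big\{D+\eta+\log\frac e\eta\int_E\lv f\,dv\Big\},\label{log1}\\
\int(Q_+(f,f)+\nu f)|\log f|\,dv\le C(1+D).\label{log2}
\end{gather}
\end{lemma}

\begin{proof}
Put $W=((1+f)\lv)^{1/12}$. Then $(\sqrt fW)^{12/7}\le2\lv f+\lv^{-5}$, so \eqref{Str} gives $\int\sqrt{ab}\,W\,d\pi\le C$. Using $\log y\le y$ for $y=\eta W\sqrt{b/a}$ and for $y=a/b$, we find
\begin{equation}\label{pt}
a\log W\le\tfrac12(a-b)\log\frac ab+a\log\frac e\eta+\eta\sqrt{ab}\,W .
\end{equation}
Integrate against $d\pi$ over $\{v\in E\}$. Together with $f\log^-f\le f\log(\lv^5/\eta)+\eta\lv^{-5}$, this proves \eqref{log1} and the loss part of \eqref{log2}.

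Exchanging $a$ and $b$ in \eqref{pt} bounds $\int b\log^+f\,d\pi$. The gain part now follows from
\[
\log^-f\le\log^+f_*+\log^+(b/a)+|\log f'|+|\log f'_*| .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem2}
Let $f$ be normalized and $k=\sqrt f-\sqrt\mu$. Then
\begin{gather}
\|k\|_*^2+\|Q(f,f)+2\sqrt\mu\,\FL k\|_{L^1}\le CD,\qquad2(\FL k,k)^{1/2}\le\sqrt D+CD,\label{rig}\\
\int\lv\,\big|f\log f-\mu\log\mu-2(1+\log\mu)\sqrt\mu\,k\big|\,dv\le C(D+D^{3/4}).\label{rig2}
\end{gather}
\end{lemma}

\begin{proof}
\emph{Step 1. If $f_n$ are normalized and $D(f_n)\to0$, then $\|k_n\|_*\to0$.}
By \eqref{log1}, $f_n^K=f_n\mathbf 1_{\{f_n\le K,|v|\le K\}}$ approximates $f_n$ in $L^1(\lv dv)$ as $K\to\infty$, uniformly in $n$. For fixed $K$, the functions $Q_+(f_n^K,f_n^K)$ have a common compact support and are bounded in $H^1$, by \eqref{gain}. Hence $Q_+(f_n,f_n)$ is precompact in $L^1$, and by \eqref{Qb} so is $\nu_nf_n$.

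The functions $\nu_n\simeq\lv$ are $1$-Lipschitz. Therefore $f_n$ is precompact in $L^1(\lv dv)$. Any limit is normalized and has $D=0$, so it equals $\mu$.

\emph{Step 2. Proof of \eqref{rig}.}
Let $M$ be a Maxwellian, $\FL_M$ the operator linearized at $M$, and $k_M=\sqrt f-\sqrt M$. Expand $\sqrt b-\sqrt a$ in $k_M$. In $L^2(d\pi)$ the linear part has norm $2(\FL_Mk_M,k_M)^{1/2}$, and the quadratic part has norm at most $C\|k_M\|_*^2$. Thus
\begin{equation}\label{lin}
2(\FL_Mk_M,k_M)^{1/2}\le\sqrt D+C\|k_M\|_*^2 .
\end{equation}
Since $\|k\|_*\le C$, it suffices to prove $\|k\|_*^2\le CD$ for small $D$. Choose $M$ to minimize $\|k_M\|_{L^2}$ in a fixed compact neighborhood of $\mu$. By Step 1 the minimum is interior and $\|k_M\|_*$ is small. Hence $k_M\perp\ker\FL_M$, and coercivity and \eqref{lin} give $\|k_M\|_*\le C\sqrt D$.

The mass, mean and collision rate of $M$ then differ from those of $\mu$ by $O(\sqrt D)$. So do its parameters, and $\|k\|_*\le C\sqrt D$. The other bounds follow from \eqref{lin} with $M=\mu$, and from the bilinear continuity of $Q$ from $L^1(\lv dv)$ to $L^1$.

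\emph{Step 3. Proof of \eqref{rig2}.}
For $D\ge1$ use \eqref{log1}. Let $D<1$ and $E=\{f>4\mu\}$. Off $E$ we have $|k|\le\sqrt\mu$, and the integrand is at most $C\lv^3k^2\le C\lv^3\mu^{1/4}|k|^{3/2}$. On $E$ we have $\sqrt\mu\le k$, and the terms containing $\mu$ obey this last bound too. Its integral is at most $C\|k\|_*^{3/2}$. Finally $\int_E\lv f\le CD$, so \eqref{log1} with $\eta=D$ gives $\int_E\lv f|\log f|\le CD\log(e/D)$.
\end{proof}

For a general $F$ let $k=\sqrt{\hat F}-\sqrt\mu$. We have $J=\rho^2r\int z_3\hat F\log\hat F\,dz$ and $2(z_3\sqrt\mu,k)=-\int z_3k^2dz$. The two lemmas therefore give
\begin{gather}
|J+2\rho^2r(\cB,k)|\le C(D+N^{1/4}D^{3/4}),\qquad|J|\le C(D+\sqrt{DN}),\label{J}\\
\int FF_*\,|\log(F/F_*)|\,d\pi\le C(D+N).\label{ratio}
\end{gather}

\subsection{A priori estimates}

A renormalized solution is absolutely continuous, up to the wall, along almost every characteristic, and \eqref{BE} holds along it. We use the chain and product rules in this sense. Define
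\[
\cC(g)=\iint|v_3-v_{*3}|\,gg_*\,dvdv_*,\qquad f_K=\min\{F,K\lv^{-5}\},\qquad g_K=F-f_K .
\]
We have $\int|\sigma_3|FF_*\,d\pi=N/2$ and $\int|\sigma_3|F'F'_*\,d\pi=\cC(F)$. These differ by at most $2\sqrt{DN}$. Hence
\begin{equation}\label{NC}
N\le4\cC(F)+16D\le4\cC(g_K)+16D+CK\int\lv F\,dv .
\end{equation}

\begin{lemma}\label{lem3}
If $0\le g\in C(I;L^1(\R\times\R^3))$, $|v|g$ and $\cT g$ are integrable, and $\|g(t)\|_{L^1}\le L$, then $\int_I\int\cC(g)\,dxdt\le L^2+L\|\cT g\|_{L^1}$.
\end{lemma}

\begin{proof}
Let $\eta_\delta$ be an even mollifier and $S_\delta=\operatorname{sgn}*\eta_\delta*\eta_\delta$. The functional
\[
\int S_\delta(x-y)\operatorname{sgn}(v_3-v_{*3})\,g(t,x,v)g(t,y,v_*)\,dvdv_*dxdy
\]
is bounded by $L^2$. Its derivative is $2\int\cC(\eta_\delta*g)\,dx$, up to an error of at most $2L\|\cT g(t)\|_{L^1}$. Integrate and apply Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem4}
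For every entropy solution, $N$ is locally integrable.
\end{lemma}

\begin{proof}
Put $\Lambda=\rho r^{-3}(1+|\bu|+r)^5$. We claim that
\begin{equation}\label{lev}
N\mathbf 1_{\{\Lambda\le K\}}\le C(\cC(f_K)+D),\qquad\int\nu f_K\,dv\le CD+CN\min\{1,K/\Lambda\}^{5/9}.
\end{equation}
In normalized variables $f_K$ becomes $\min\{\hat F,K\tau r^3\langle\bu+rz\rangle^{-5}\}$. If $\Lambda\le K$, this is at least $\min\{\hat F,\mu\}$ on the unit ball, and \eqref{rig} gives the first bound. For the second, use $\hat F\le2\mu+2k^2$, the inequality $\min\{a,b\}\le a^{4/9}b^{5/9}$, and
\[
\int\langle z\rangle\mu^{4/9}\langle\bu+rz\rangle^{-25/9}dz\le C(1+|\bu|+r)^{-25/9},
\]
which holds because $25/9<3$.

Fix a bounded time interval and $0\le\chi\in C_c^1(\R_+)$. Constants may now depend on $F$, $\chi$ and $\e$. For $K\ge1$ put
\[
S(K)=\iint\chi^2N\mathbf 1_{\{\Lambda\le K\}},\qquad I(K)=\iiint\chi^2\nu f_K\le CK .
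\]
Apply Lemma \ref{lem3} to $\chi f_K$, and use \eqref{Qb} and \eqref{lev}. This yields
\[
S(K)\le C(1+\sqrt{I(K)}),\qquad I(K)\le C+C\sum_{i\ge0}2^{-5i/9}S(2^iK).
\]
The first bound shows that $Z=\sup_{i\ge0}2^{-i/2}S(2^iK)$ is finite. Since $5/9>1/2$, the second gives $I(2^iK)\le C+C2^{i/2}Z$. Thus $Z\le C(1+\sqrt Z)$, with $C$ independent of $K$. Let $K\to\infty$.
\end{proof}

Now let $\chi$ be Lipschitz and compactly supported in $\R_+$, with $0\le\chi\le1$. Let $L$ bound the mass of $g_K$ on $\operatorname{supp}\chi$ during a time interval $I$. Lemma \ref{lem3} and \eqref{Qb} give
\begin{equation}\label{cross}
\int_I\!\int\chi^2\cC(g_K)\le L^2+L\int_I\!\int\Big\{|\chi'|\int\lv F\,dv+\frac\chi\e(D+2\sqrt{DN})\Big\}.
\end{equation}
Insert this in \eqref{NC}. By Lemma \ref{lem4} the term containing $N$ can be absorbed, so
\begin{equation}\label{Nb}
\int_I\!\int\chi^2N\le C\Big\{L^2+(K+L\|\chi'\|_\infty)\int_I\!\int_{\operatorname{supp}\chi}\!\int\lv F+\Big(1+\frac{L^2}{\e^2}\Big)\int_I\!\int D\Big\}.
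\end{equation}

\begin{remark}\label{UI}
Suppose that $\e\to0$, $|I|\ge1$, and that $\sup_IH(F|M_{\theta_\infty})$ and $\e^{-2}\fint_I\int D$ stay bounded. Then $N$ is locally uniformly integrable for the measure $dxdt/|I|$. Indeed, \eqref{Nb} bounds it in $L^1$. By \eqref{ent} we may take $L=C/\log K$, so \eqref{cross} makes the first term on the right of \eqref{NC} small for large $K$. The second term tends to zero, and the third is uniformly integrable by \eqref{ent}.
\end{remark}

We next pass to the mass coordinate. Suppose that $|g|\le CF$ and that $\cT g$ is locally integrable. Since $\cT m=\rho v_3-j$ and $|\rho v_3-j|\le\nu$, the product rule gives
\begin{equation}\label{weak}
\frac d{dt}\iint\phi g=\int\Big\{(\phi_t+u\phi_x)\int g\,dv+(\phi_x+\rho\phi_m)\int(v_3-u)g\,dv+\phi\int\cT g\,dv\Big\}dx
\end{equation}
for $C^1$ functions $\phi(t,x,m)$ with compact support in $x>0$ or in $m>0$. In particular, if $\cT g=0$ where $\rho=0$,
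\begin{equation}\label{lag}
\pa_t\Big(\tau\int g\,dv\Big)+\pa_m\int(v_3-u)g\,dv=\tau\int\cT g\,dv .
\end{equation}
Let $\beta_l(0)=0$, and let $\beta_l'(y)$ be $\log y$ truncated to $[-l,l]$. Both $\beta_l'(y)$ and $\beta_l(y)/y$ are $1$-Lipschitz functions of $\log y$.

\begin{lemma}\label{lem5}
Put $w=\tau J/\e$ and $\sd=\tau D/\e^2$. Every entropy solution satisfies
\begin{equation}\label{sbal}
\pa_ts=\e(\pa_mw+\sd),\qquad m>0,
\end{equation}
in integrated form between any two times. For every weight $\Theta$ and a.e.\ $t$,
\begin{equation}\label{ball}
\cF_\Theta(t)+\tfrac12|\fm(t)|+\frac1\e\int_0^t\!\!\int\Theta D\,dxdt\le\cF_\Theta(0)+\int_0^t\!\!\int\Theta'J\,dxdt .
\end{equation}
Without the term $|\fm|$, this holds for every $t$.
\end{lemma}

\begin{proof}
Take $g=\beta_l(F)$ in \eqref{lag} and let $l\to\infty$. The flux, multiplied by $\rho$, is
\[
\frac12\iint(v_3-v_{*3})FF_*\Big(\frac{\beta_l(F)}F-\frac{\beta_l(F_*)}{F_*}\Big)dvdv_* .
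\]
It tends to $J$ in $L^1_{\rm loc}$ by \eqref{ratio} and dominated convergence. The source is $\e^{-1}\tau\int Q\,\{\beta_l'(F)-\beta_l'(\rho r^{-3})\}\,dv$. The last integral tends to $-D$ in $L^1_{\rm loc}$ by \eqref{log2}. This proves \eqref{sbal}.

A direct computation gives
\begin{equation}\label{free}
\Theta\,h(F|M_\Theta)=\tfrac12\int|v|^2F\,dv+1-\Theta\rho s+\tfrac52\rho\Theta(\log\Theta-1).
\end{equation}
Thus $\cF_\Theta-\cF_{\Theta_\ell}=-\int(\Theta-\Theta_\ell)s\,dm+\text{const}$. Test \eqref{sbal} with $\Theta-\Theta_\ell$ and use Definition \ref{def}(iv). For large $\ell$, the region $\ell<m<2\ell$ lies in $1<x<C\ell$. By \eqref{Nb} the integral of $N$ over it is $O(\ell)$, and \eqref{J} gives
\begin{equation}\label{tail}
\int_0^t\!\!\int|\Theta_\ell'J|\,dxdt\le C\ell^{-1/2}.
\end{equation}
This proves \eqref{ball}. The last assertion follows from Fatou's lemma.
\end{proof}

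The right side of \eqref{free} is nonnegative for every number $\Theta>0$. Choosing $\Theta=e^{2s/5}$ gives $\frac12\int|v|^2F\,dv+1\ge\frac52\rho e^{2s/5}$. Hence
\begin{equation}\label{gibbs}
\cF_\Theta\ge E_\Theta[s]:=\int_0^\infty\Big\{\tfrac52e^{2s/5}-\Theta s+\tfrac52\Theta(\log\Theta-1)\Big\}dm ,
\end{equation}
and the integrand is nonnegative. So a bound on $\cF_\Theta$ bounds $s-\frac52\log\theta_\infty$ in $L^1+L^2$, and $e^{2s/5}$ in $L^1(0,R)$.

\begin{lemma}\label{lem6}
If $H(F(0)|M_{\theta_\infty})\le H_0$ and $t_*<\infty$, then
\[
\operatorname*{ess\,sup}_{t\le t_*/\e}\big\{H(F(t)|M_{\theta_\infty})+|\fm(t)|\big\}+\frac1\e\int_0^{t_*/\e}\!\!\int D\,dxdt\le C(H_0,t_*).
\]
\end{lemma}

\begin{proof}
We choose $\eta$ small, then $K$ large, and then $\ell\ge1+H_0$ large. Write $\cF=\cF_{\Theta_\ell}$, so that $\cF(0)\le C\ell$. Let $I=[0,t]\subset[0,t_*/\e]$ be an interval on which
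\begin{equation}\label{boot}
\int_0^{2K\ell}\!\!\int g_K\,dvdx\le\eta\ell,\qquad m(\cdot,K\ell)\ge2\ell .
\end{equation}
Since $m\le CKx+\eta\ell$ for $x\le2K\ell$, the region $\ell<m<2\ell$ lies in $[c\ell/K,K\ell]$. Take $\chi=1$ there, with support in $(0,2K\ell)$ and $|\chi'|\le CK/\ell$.

Put $\mathcal D=\e^{-1}\int_I\int\Theta_\ell D$. By \eqref{J}, \eqref{Nb} and \eqref{ent},
\begin{align*}
\int_I\!\int|\Theta_\ell'J|&\le\Big(\frac14+\frac C\ell\Big)\mathcal D+\frac{C\e}{\ell^2}\int_I\!\int\chi^2N\\
&\le\Big(\frac14+\frac C\ell+C\eta^2\Big)\mathcal D+C+\frac{C_Kt_*}{\ell^2}\big(\ell+\sup_I\cF\big).
\end{align*}
Thus \eqref{ball} gives $\cF+|\fm|+\mathcal D\le C_1\ell$ on $I$, with $C_1$ independent of $K$ and $\ell$.

By \eqref{ent}, the mass of $g_K$ is then at most $CC_1\ell/\log K$, and $K\ell\le C(m(\cdot,K\ell)+C_1\ell)$. For large $K$ both inequalities in \eqref{boot} are therefore strict. They are strict at $t=0$ for the same reason. Both quantities are continuous in time, so \eqref{boot} holds up to $t_*/\e$. The conclusion follows from \eqref{tri}.
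\end{proof}

\subsection{Limits on the acoustic time scale}

\begin{proposition}\label{prop}
Let $A,R\ge1$. There is a function $\omega(T)\to0$ as $T\to\infty$ with the following property. Let $T$ be a large integer. Let $F^n$ be time translates of entropy solutions, with $\e_n\to0$, which satisfy on $(0,T)$
\[
H(F^n|M_{\theta_\infty})+|\fm^n|\le A,\qquad\fint_0^T\!\!\int\sd^n\,dmdt\le A .
\]
Then there are a subsequence and a positive $\vartheta\in H^1(0,R)$, with $\vartheta(0)=1$, such that
\begin{gather}
\limsup_n\fint_0^T\!\!\int\psi\,|s^n-\tfrac52\log\vartheta|\,dmdt\le\omega(T),\label{Pa}\\
\limsup_n\Big|\fint_0^T\!\!\int\psi\,(w^n-\kappa\vartheta^{-3/2}\vartheta_m)\,dmdt\Big|\le\omega(T),\label{Pb}\\
\kappa\int\psi\,\vartheta^{-5/2}\vartheta_m^2\,dm\le\liminf_n\fint_0^T\!\!\int\psi\,\sd^n\,dmdt+\omega(T)\label{Pc}
\end{gather}
for all $\psi\in C_c(0,R)$ with $0\le\psi\le1$. In \eqref{Pc}, $\psi\in C_c[0,R)$ is allowed.
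\end{proposition}

\begin{proof}
Constants $C$ depend on $A$ and $R$, but not on $T$. We pass to subsequences freely.

\smallskip
\emph{Step 1. The limit flow.}
By Remark \ref{UI}, $N^n$ is locally uniformly integrable. By \eqref{Qb}, $\cT F^n$ is bounded in $L^1_{\rm loc}$. The averaging lemma gives a.e.\ convergence of $\int\varphi F^ndv$, for $\varphi=\lv$ and for a countable dense family in $C_c(\R^3)$. Hence the mass, momentum and collision rate converge a.e.\ to those of the weak limit $M$. Also $D^n\to0$ a.e.

By \eqref{rig}, $F^n\to M$ in $L^1(\lv dv)$ for a.e.\ $(t,x)$, and $M$ is either zero or a Maxwellian. Quantities without an index refer to $M$. With $\theta=r^2$ and $p=\rho\theta$, we have
\[
M=e^{-s}\mu\Big(\frac{v-\bu}r\Big),\qquad p=e^{-s}\theta^{5/2},\qquad\rho r=e^{-s}\theta^2 .
\]
Moreover $m^n\to m$ locally uniformly, $\pa_tm=-j$, and $H(M|M_{\theta_\infty})\le A$. In particular $\int\{|\bu|^2+(1-p)_+^2\}\,dm\le C$.

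By \eqref{rig}, $f^n=2\rho^n\sqrt{r^n}\,k^n/\e_n$ has a weak limit $f$ in $L^2(dtdx;L^2(\langle z\rangle dz))$. Since $\rho^n\sqrt{r^n}$ converges in $L^2_{\rm loc}$, \eqref{rig} and \eqref{J} give
\begin{equation}\label{q}
\tau\int\varphi\,\cT M\,dv=-\sqrt r\,\big(\varphi(\bu+r\,\cdot)\sqrt\mu,\FL f\big),\qquad w^n\rightharpoonup w:=-\sqrt r\,(\cB,f).
\end{equation}
Here $\cT M$ is locally integrable and vanishes where $\rho=0$. Thus \eqref{weak} and \eqref{lag} apply to $M$.

Put $\sd=\tau(\FL f,f)$. Since $D(\hat F^n)\to0$ a.e.\ on $\{\rho>0\}$, the last bound in \eqref{rig} and weak lower semicontinuity give
\begin{equation}\label{lsc}
\iint\psi\,\sd\,dmdt\le\liminf_n\iint\psi\,\sd^n\,dmdt,\qquad0\le\psi\in C_c[0,\infty).
\end{equation}
By \eqref{q} and the Cauchy--Schwarz inequality,
\begin{equation}\label{src}
\Big|\tau\int\varphi\,\cT M\,dv\Big|\le C\sqrt{\rho r\sd}\;\|\varphi(\bu+r\,\cdot)\sqrt\mu\|_* .
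\end{equation}
On the right we may subtract any collision invariant from $\varphi$. Note that $\sqrt{\rho r\sd}\in L^1_{\rm loc}(dtdm)$.

\smallskip
\emph{Step 2. Time derivatives and a pressure bound.}
Take $g=\beta_l(M)$ in \eqref{lag}. The flux vanishes by symmetry. The source tends to zero by \eqref{src}, because $\log M$ is a collision invariant. Hence $s=s(m)$ does not depend on $t$. Using \eqref{lag} again, we get
\begin{equation}\label{orth}
\int\beta'(M)\cT M\,dv=0\quad\text{for every }\beta\in C^1\text{ with }\beta(0)=0\text{ and }\beta'\text{ bounded}.
\end{equation}

Next take $g=e^{i\xi v_1}M$ with $\xi$ rational. The flux vanishes again, and the density has modulus $e^{-\xi^2r^2/2}$. So $|\pa_te^{-\xi^2r^2/2}|\le C\sqrt{\rho r\sd}$. Choosing $\xi\simeq1/r$, we see that $\log r$ is absolutely continuous in $t$ for a.e.\ $m$, with
\begin{equation}\label{rt}
|\pa_t\log r|\le C\sqrt{\rho r\sd}.
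\end{equation}

The limit of Definition \ref{def}(iii) is $\pa_tj+\pa_xP=0$, for a measure $P\ge\rho u^2+p$. Let $\varrho\ge1$, and let $\psi(m)$ increase from $0$ to $1$ inside $(0,\varrho)$. We have $m\ge\varrho$ for $x\ge C\varrho$. Let $\chi(x)$ decrease linearly from $1$ to $0$ on $[C\varrho,2C\varrho]$. After mollification in $x$,
\[
\frac d{dt}\int j_\delta\psi(m_\delta)\chi\,dx=\int\psi'(m_\delta)\chi\,(\rho_\delta P_\delta-j_\delta^2)\,dx+\int\psi(m_\delta)\chi'P_\delta\,dx .
\]
The first integrand on the right is nonnegative. Fatou's lemma, \eqref{ent} and the arbitrariness of $\psi$ give, for every interval $I\subset(0,T)$,
\begin{equation}\label{pb}
\int_Ip(t,m)\,dt\le(1+C\varrho^{-1/2})|I|+C\varrho^{1/2}\qquad\text{for a.e.\ }m<\varrho .
\end{equation}
By \eqref{rt}, $|\pa_tr|\le C\sqrt{pr\sd}$. If $|I|=1$ and $m<R$, then \eqref{pb} implies $\sup_Ir\le C\int_I(r+\sd)\,dt$. Using \eqref{pb} once more and summing over unit intervals, we obtain
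\begin{equation}\label{pr}
\fint_0^T\!\!\int_0^Rpr\,dmdt\le C .
\end{equation}
The same argument shows that $pr$ is integrable on every bounded range of $m$.

\smallskip
\emph{Step 3. Regularity of the entropy.}
For $\beta$ as in \eqref{orth}, define
\[
G_0(s)=e^s\int\beta(e^{-s}\mu)\,dz,\qquad G_1(s)=e^s\int z_3^2\beta(e^{-s}\mu)\,dz,\qquad\gamma_\beta=z_3\beta'(e^{-s}\mu)\sqrt\mu .
\]
Integration by parts in $z_3$ gives $G_1'=G_1-G_0$ and $(\gamma_\beta,\cB)=\frac52G_1'$.

Take $g=\varphi(v_3)\beta(M)$ in \eqref{weak}, where $\varphi$ is a truncation of the identity. By symmetry and \eqref{orth}, we may replace $\varphi(v_3)$ by $\varphi(v_3)-\varphi(u)$ in the flux and in the source. These are then bounded by $Cp$ and $C\sqrt{pr\sd}$. By Step 2 we can remove the truncation. So \eqref{weak} holds for $g=v_3\beta(M)$, and in particular
\begin{equation}\label{mom}
\pa_t(uG_0(s))+\pa_m(pG_1(s))=S_\beta:=-r^{3/2}(\gamma_\beta,\FL f).
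\end{equation}

The choice $\beta(y)=y$ gives $u_t+p_m=0$. Hence $\Pi(m)=\fint_0^Tp\,dt$ satisfies $\|\Pi'\|_{L^2}\le C/T$. By Step 1, its mean over $0<m<T$ is at least $1-CT^{-1/2}$. With \eqref{pb} for $\varrho=T$, this gives
\begin{equation}\label{Pi}
|\Pi-1|\le CT^{-1/2}\quad\text{on }[0,R].
\end{equation}
Averaging \eqref{mom} in time, we find
\[
\Pi\,\pa_mG_1(s)=-G_1'(s)\Pi'+\fint_0^TS_\beta\,dt .
\]
Take $\beta=-\beta_l$. Then $0\le G_1'\le1$, and $|S_\beta|\le C\sqrt{pr\sd}$ uniformly in $l$, because a constant may be subtracted from $\beta'$. As $l\to\infty$, $G_1(s)\to s+\text{const}$. By \eqref{pr}, \eqref{Pi} and \eqref{gibbs}, we conclude that
\begin{equation}\label{sW}
\|s\|_{W^{1,1}(0,R)}\le C .
\end{equation}

\smallskip
\emph{Step 4. Fourier's law and absence of vacuum.}
Let $\phi(t,x)$ be a test function supported in $\{m<R\}$. Use \eqref{weak} for $v_3\beta(M)$ with $\phi$, and for $v_3M$ with $\phi\,G_0(s(m))$. The latter is justified by approximation, using \eqref{pb} and \eqref{sW}. Subtraction gives
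\[
\pa_x\big(pG_1'(s)\big)=\rho\,\big(S_\beta-pG_0'(s)s_m\big).
\]
The right side is integrable on $\{m<R\}$. For $\beta=-\beta_l$ with $l$ large we have $G_1'(s)\ge\frac12$. Therefore $p_x$ is integrable on this region. Thus for a.e.\ $t$ the pressure is continuous in $x$, and $p_m\in L^1((0,T)\times(0,R))$.

For general $\beta$, \eqref{mom} now reads
\[
-r^{3/2}(\gamma_\beta,\FL f)=G_1'(s)(p_m+ps_m)=\frac{p\theta_m}\theta(\gamma_\beta,\cB).
\]
As $\beta$ runs over a suitable countable family, the $\gamma_\beta$ are dense for $\|\cdot\|_*$ among functions of the form $z_3\gamma(|z|)$. The function $\FL^{-1}\cB$ has this form. So $(\cB,f)=-\kappa\rho\sqrt r\,\theta_m/\theta$. Since $(\cB,f)^2\le\kappa(\FL f,f)$, we obtain
\begin{equation}\label{four}
w=\kappa e^{-s}\theta\theta_m,\qquad\sd\ge\kappa e^{-s}\theta_m^2 .
\end{equation}
In particular $\theta\in L^2(0,T;H^1(0,R))$.

By \eqref{rt}, $|\pa_t\theta^{-1}|\le C\sqrt\sd$. By \eqref{Pi}, $\sup_t\theta\ge c>0$. Hence $\sup_t\theta^{-2}\in L^1(0,R)$. An $H^1$ function with a zero cannot have an integrable inverse square. So for a.e.\ $t$, $\theta(t,\cdot)$ is positive on $[0,R]$. Since $p$ is continuous in $x$, there is no vacuum in $\{m<R\}$.

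Consequently $x=\int_0^m\tau\,dm'$. Using \eqref{weak} with $g=M$ and $\phi=x\psi(t,m)$, we get $u=\int_0^m\tau_t\,dm'$. Here $|\tau_t|\le C\sqrt{\sd/\theta}$, and $\int_0^R\theta^{-1}dm\le C\int_0^R(1+\tau)\,dm\le C$. Thus
\begin{equation}\label{um}
u_m=\tau_t,\qquad u(t,0)=0,\qquad\fint_0^T\|u_m\|_{L^1(0,R)}^2\,dt\le C .
\end{equation}

\smallskip
\emph{Step 5. The wall temperature.}
Put $\phi(t)=T^{-1}\sin(\pi t/T)$. We first bound $\bu_\parallel$ near the wall. Apply \eqref{lag} to $g=v_3\min\{|v_\parallel|,l\}M$, truncating $v_3$ as in Step 3. The density is $uV_l$ and the flux is $pV_l$, where
\[
V_l=\int\min\{|\bu_\parallel+rz_\parallel|,l\}\,\mu\,dz .
\]
By \eqref{src}, the source is at most $C(|u|+r)\theta^{3/2}\sqrt\sd$. This is integrable, because the energy is bounded and $\|\theta\|_\infty^3\le C(1+\|\theta_m\|_2^2)$ on $(0,R)$. Hence the variation of $\int\phi\,pV_l\,dt$ on $(0,R)$ is bounded independently of $l$. Letting $l\to\infty$ gives
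\begin{equation}\label{tang}
\operatorname*{ess\,sup}_{m<R}\int\phi\,p\,|\bu_\parallel|\,dt<\infty .
\end{equation}

Let $\Xi^n=F^n/(\mu+F^n)$ and $\Xi=M/(\mu+M)$. On a bounded set $B$ of velocities, \eqref{Qb} gives
\begin{equation}\label{tr}
\int_B|\cT\Xi^n|\,dv\le\frac{C_B}{\e_n}\Big\{D^n+\Big(D^n\int\lv F^ndv\Big)^{1/2}\Big\}.
\end{equation}
The integral of the right side over $(0,T)\times(0,\delta)$ tends to zero when $n\to\infty$ and then $\delta\to0$. For $v_3>0$, the trace of $\Xi^n$ is independent of $v$, by \eqref{BC}. So every weak-$*$ limit of $\fint_0^\delta\Xi\,dx$, as $\delta\to0$, is independent of $v$ on $\{v_3>0\}$.

Suppose that $\theta(t,0)>1$ on a set of times of positive measure. On a smaller set of positive measure, $(\rho,u,\theta)$ converges uniformly as $x\to0$, with $u\to0$ and with $\rho$ and $\theta-1$ in a compact subset of $(0,\infty)$. Take such $t$, small $x$, and $v$ in a compact subset of $\{v_3>0\}$. Then $\Xi(v+e_3)-\Xi(v)$ is positive, and it is bounded away from zero where $\bu_\parallel$ is bounded. By \eqref{tang} it cannot tend weakly to zero, a contradiction. The case $\theta(t,0)<1$ is symmetric. Hence $\theta(t,0)=1$ for a.e.\ $t$.

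\smallskip
\emph{Step 6. The sound waves vanish.}
By Step 5, $p(t,0)=e^{-s(0)}$ does not depend on $t$. So it equals $\Pi(0)$. Put
\[
\alpha(m)=e^{2s/5},\qquad\Gamma(p)=p-\tfrac52p^{2/5}+\tfrac32 .
\]
The function $\Gamma$ is convex and nonnegative, and it vanishes only at $p=1$. Since $\alpha\Gamma'(p)=\alpha-\tau$, the equations $u_m=\tau_t$ and $p_m=-u_t$ give
\[
\pa_m\big(\tfrac12u^2+\alpha\Gamma\big)=\pa_t\big(u(\tau-\alpha)\big)+\alpha_m\Gamma .
\]
All terms are integrable by \eqref{pb}, \eqref{sW}, \eqref{four} and \eqref{um}. Thus $Y(m)=\int\phi\,(\frac12u^2+\alpha\Gamma)\,dt$ satisfies
\[
Y'\le\tfrac25|s_m|\,Y+\frac\pi T\fint_0^T|u|\,|\tau-\alpha|\,dt .
\]
By \eqref{um}, the integral of the last term over $(0,R)$ is at most $C/T$. By \eqref{Pi} and $u(t,0)=0$, also $Y(0)\le C/T$. Gronwall's inequality gives $Y\le C/T$ on $[0,R]$.

Since $\Pi\le2$, it follows that $\fint_0^Tp^{4/5}dt\to1$ as $T\to\infty$, uniformly on $[0,R]$, at a rate depending only on $A$ and $R$. Define
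\[
\vartheta=\Big(\fint_0^T\theta^2dt\Big)^{1/2}=\alpha\Big(\fint_0^Tp^{4/5}dt\Big)^{1/2}.
\]
Then $\vartheta(0)=1$, and $s-\frac52\log\vartheta\to0$ uniformly. By \eqref{four},
\[
\fint_0^Tw\,dt=\kappa e^{-s}\vartheta\vartheta_m,\qquad\fint_0^T\sd\,dt\ge\kappa e^{-s}\vartheta_m^2 .
\]
With \eqref{q} and \eqref{lsc}, this proves \eqref{Pb} and \eqref{Pc}.

\smallskip
\emph{Step 7. The entropy does not concentrate.}
It remains to prove $s^n\to s$ in $L^1_{\rm loc}$. By \eqref{rig2}, $F^n\log F^n\to M\log M$ in $L^1(\lv dv)$ for a.e.\ $(t,x)$ with $m<R$. So $\Phi(s^n)\rightharpoonup\Phi(s)$ in the variables $(t,m)$ for every bounded continuous $\Phi$, that is, $s^n\to s$ in measure. By \eqref{gibbs}, $(s^n)^+$ is uniformly integrable. By \eqref{sbal}, there is then a measure $\lambda\ge0$ on $(0,R)$, independent of time, such that $s^n(t)\rightharpoonup s-\lambda$ for all $t$. We must show that $\lambda=0$.

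Fix $0\le\zeta\in C_c^\infty(0,R)$ and put
\[
\Sigma^n(t,x)=\int_0^x\zeta(m^n)\int(F^n\log F^n-F^n)\,dvdx' .
\]
Define $\Sigma=\Sigma(m)$ from $M$ in the same way. As a function of $m$, $\Sigma^n$ is the sum of an equicontinuous function and a nondecreasing one. Hence $\Sigma^n\to\Sigma+\int_0^m\zeta\,d\lambda$ boundedly a.e.

Let $g^n=\arctan(v_3)\beta(F^n)$, where $0\le\beta\in C_c^\infty(0,\infty)$. By \eqref{sW} we can choose $\beta$ so that $\beta(M)\not\equiv0$ for every $m<R$. Then $b=\int(v_3-u)g\,dv$ is positive, and it is continuous in $m$ for a.e.\ $t$.

Multiply the equation for $g^n$ by $\psi(t,m^n)\Sigma^n$, where $0\le\psi\in C_c^\infty((0,T)\times(0,R))$. We get
\begin{equation}\label{dc}
0=\iint\Sigma^n\int\cT(\psi g^n)\,dv+\iint\psi\Big\{\zeta Z^n+\mathcal R^n\int g^ndv\Big\},
\end{equation}
where
\[
Z^n=\iint g^n\,(v_3-v_{*3})F^n_*(\log F^n_*-1)\,dvdv_*,\qquad\mathcal R^n=\int_0^x\Big(\zeta'J^n-\frac{\zeta D^n}{\e_n}\Big)dx' .
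\]
To justify \eqref{dc}, first replace $F\log F-F$ by $\beta_l(F)$ in $\Sigma^n$. This gives a bounded $W^{1,1}_{\rm loc}$ function, so the product rule applies. Then let $l\to\infty$ as in Lemma \ref{lem5}. Since $\log F^n$ is bounded on the support of $g^n$, \eqref{ratio} supplies the domination, and it gives $|Z^n|\le C(D^n+N^n)$.

Thus $Z^n$ is uniformly integrable, and $\zeta Z^n\to\rho\,b\,\Sigma_m$ in $L^1$. Also $\mathcal R^n\to0$ in $L^1_tL^\infty_x$. The functions $\int\cT(\psi g^n)\,dv$ are uniformly integrable by \eqref{Qb}, so they converge weakly in $L^1$.

By \eqref{lag}, $B(m)=\int\psi b\,dt$ is absolutely continuous, with $B'=\int\tau\int\cT(\psi g)\,dvdt$. The limit of \eqref{dc} is therefore
\[
0=\int\Big(\Sigma+\int_0^m\zeta\,d\lambda\Big)B'\,dm+\int\Sigma_mB\,dm=-\int B\zeta\,d\lambda .
\]
Choose $\psi>0$ on $(T/3,2T/3)\times\operatorname{supp}\zeta$. By Fatou's lemma the continuous version of $B$ is positive on $\operatorname{supp}\zeta$. Hence $\lambda=0$, and \eqref{Pa} follows.
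\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

In this subsection $t\in[0,t_*]$ is the slow time, so all quantities are evaluated at time $t/\e$. Then \eqref{sbal} reads
\begin{equation}\label{slow}
\pa_ts^\e=\pa_mw^\e+\sd^\e .
\end{equation}
By Lemma \ref{lem6}, $\sd^\e$ is bounded in $L^1$. By \eqref{J} and Remark \ref{UI}, $w^\e$ is locally uniformly integrable as $\e\to0$. Fix a weight $\Theta$. The hypothesis on the data and \eqref{ent} give $s^\e(0)\rightharpoonup s_0=\frac52\log\theta_0$ and $\cF^\e_\Theta(0)\to E_\Theta[s_0]$. It suffices to prove the theorem along a subsequence of any given sequence $\e\to0$.

\smallskip
\emph{Step 1. Passage to the limit.}
For each large integer $i$, apply Proposition \ref{prop} with $A=R=i$, and choose $T_i$ with $\omega(T_i)\le1/i$. Divide $[0,t_*]$ into intervals of length $\e T_i$. Call an interval good if it is complete and the mean of $\int\sd^\e dm$ over it is at most $i$. The other intervals have total length at most $C/i+\e T_i$.

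Consider the $i$-Lipschitz functions $\psi$ with values in $[0,1]$ and support in $[1/i,i-1]$, or in $[0,i-1]$ in the case of \eqref{Pc}. These families are compact. Arguing by contradiction, we find $\e=\e_i\le1/(iT_i)$ in the given sequence with the following property: on each good interval, some $\vartheta$ satisfies \eqref{Pa}--\eqref{Pc} for all these $\psi$, without the limits in $n$ and with error $2/i$.

Let $\vartheta^i(t,m)$ be this function on each good interval, and let $\vartheta^i=1$ elsewhere. Put $y^i=(\vartheta^i)^{-1/4}$. Then $y^i(t,0)=1$, and
\[
s^i+10\log y^i\to0\ \text{ in }L^1_{\rm loc},\qquad w^i+2\kappa\,\pa_m(y^i)^2\to0\ \text{ in distributions}.
\]
Moreover $16\kappa\iint\phi\,(y^i_m)^2\le\iint\phi\,\sd^i+o(1)$ for all $0\le\phi\in C^1_c([0,t_*]\times[0,\infty))$.

On a compact interval of $(0,\infty)$, $\int|\log y^i|\,dm\le C$ for all $t$, by \eqref{Pa}. So for large $K$,
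\[
\|(y^i-K)_+\|_\infty^2\le\frac C{\log K}\|y^i_m\|_2^2 .
\]
Hence $(y^i)^2$ is locally uniformly integrable, and by \eqref{gibbs} so is $\log y^i$. The truncations of $\log y^i$ are bounded in $L^2_tH^1_{\rm loc}$. Therefore translations of $s^i$ in $m$ are equicontinuous in $L^1_{\rm loc}$. Together with \eqref{slow}, this makes $s^i$ precompact in $L^1_{\rm loc}$.

Along a subsequence, $s^i\to s=\frac52\log\theta$, where $\theta$ is still to be identified. The function $y=\theta^{-1/4}$ satisfies $y_m\in L^2((0,t_*)\times\R_+)$ and $y(t,0)=1$. Furthermore
\begin{equation}\label{lim1}
s(t)=s_0+\int_{[0,t]}(\pa_mw+\sd),\qquad w=\kappa\theta^{-3/2}\theta_m,\quad\sd=\kappa\theta^{-5/2}\theta_m^2+\varsigma,
\end{equation}
for a.e.\ $t$, where $\varsigma\ge0$ is a finite measure on $[0,t_*)\times\R_+$. By \eqref{ball} and \eqref{gibbs}, for a.e.\ $t$,
\begin{equation}\label{lim2}
E_\Theta[s(t)]\le\limsup_i\cF^i_\Theta(t)\le\mathcal E(t):=E_\Theta[s_0]+\int_{[0,t]}\!\int(\Theta'w-\Theta\,\sd).
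\end{equation}

\smallskip
\emph{Step 2. A lower bound.}
Choose $0<\theta_-<\theta_+$ so that $\theta_0$ and $\Theta$ take values in $[\theta_-,\theta_+]$. Put $n=\frac52\log\theta_--s$ and
\[
I(t)=\max_{0\le\psi\in H^1_0(\R_+)}\Big\{\int n\psi\,dm-\frac12\|\psi\|_{H^1}^2\Big\}.
\]
This is half the squared distance in $H^{-1}$ from $s-\frac52\log\theta_\infty$ to a closed convex set. It is therefore a $C^1$ function of $s$, with gradient $-\psi$, where $\psi$ is the maximizer. By \eqref{gibbs}, $\psi$ is bounded. Also $I=\frac12\|\psi\|_{H^1}^2$, and $\psi$ solves a one-dimensional obstacle problem, so that $\psi_{mm}=(\psi-n)\mathbf 1_{\{\psi>0\}}$.

Since $\|y\|_\infty\le C(1+\|y_m\|_2)$, we have $w=-2\kappa\,\pa_my^2\in L^1_tL^2_m$. Mollify \eqref{lim1} in time, with $s=s_0$ for $t<0$, and discard $\sd\ge0$. In the limit,
\[
I'\le\int\psi_mw\,dm\le2\kappa\int_{\{\psi>0\}}(\psi-n)(y^2-\theta_-^{-1/2})\,dm .
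\]
The boundary term $2\kappa\psi_m(0)(1-\theta_-^{-1/2})$ is nonpositive and has been dropped. Now $y^2-\theta_-^{-1/2}=\theta_-^{-1/2}(e^{n/5}-1)$. So the last integrand is positive only where $0<n<\psi$, and there it is at most $C\psi^2$. Thus $I'\le CI$ and $I(0)=0$. It follows that $\theta\ge\theta_-$, and hence $w\in L^2_{t,m}$.

\smallskip
\emph{Step 3. Identification of the limit.}
Let $B(s)=\frac52e^{2s/5}$ for $e^{2s/5}\le\theta_+$, continued affinely as a $C^1$ function. Let $E^\flat\le E_\Theta$ be the functional \eqref{gibbs} with $B(s)$ in place of $\frac52e^{2s/5}$. Put $\theta^\flat=B'(s)=\min\{\theta,\theta_+\}$. Then $\theta^\flat-\Theta$ is bounded and lies in $L^2_tH^1_0$. By convexity,
\[
E^\flat[s(t+\delta)]-E^\flat[s(t)]\ge\int(\theta^\flat(t)-\Theta)\big(s(t+\delta)-s(t)\big)\,dm .
\]
For $-\delta<t<0$ put $s(t)=s_0$, and replace $\theta^\flat$ by an $L^2$ approximation of $\theta_0$ that lies in $\Theta+C_c^\infty$ and has values in $[\theta_-,\theta_+]$. The inequality then holds with an arbitrarily small error, independent of $\delta$.

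Insert \eqref{lim1}, integrate in time from $-\delta$, divide by $\delta$, and let $\delta\to0$. We have $\theta^\flat\ge\theta_-$ and $\kappa\theta^\flat\theta^{-5/2}\theta_m^2\ge\theta^\flat_mw$. Hence, for a.e.\ $t$,
\[
E^\flat[s(t)]\ge\mathcal E(t)+\theta_-\,\varsigma([0,t]\times\R_+).
\]
Comparison with \eqref{lim2} gives $\varsigma=0$, $\theta\le\theta_+$ and $\mathcal E(t)=E_\Theta[s(t)]$.

Now $s$ is bounded and $s_m\in L^2$. After mollification in $m$ we may multiply \eqref{lim1} by $\theta$, and we obtain \eqref{heat}. By uniqueness, $\theta$ is the solution in the statement.

\smallskip
\emph{Step 4. Convergence in entropy.}
The measure $\sd$ has no atoms in time, and $\theta-\Theta\in C_tL^2_m$. So for every $t<t_*$ we have $s^i(t)\rightharpoonup s(t)$ and $\limsup_i\cF^i_\Theta(t)\le E_\Theta[s(t)]$. Let $\tilde\Theta$ be another weight with values in $[\theta_-,\theta_+]$. By \eqref{free}, the difference $\cF_{\tilde\Theta}-\cF_\Theta$ is affine in $s$, with a coefficient in $C_c^\infty$. Hence
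\[
\limsup_i\cF^i_{\tilde\Theta}(t)\le E_{\tilde\Theta}[s(t)]\le C\|\tilde\Theta-\theta(t)\|_{L^2}^2 ,
\]
and the right side can be made arbitrarily small.

By \eqref{ent}, $|\int_0^{m^i(t,x)}\tilde\Theta\,dm-x|\le C(\cF^i_{\tilde\Theta}+(x\cF^i_{\tilde\Theta})^{1/2})$. So $m^i(t,\cdot)$ converges to the mass coordinate of $\bar M(t)$. Then \eqref{tri} gives
\[
\limsup_iH(F^i|\bar M(t))\le C\|\tilde\Theta-\theta(t)\|_{L^2}^2 .
\]
Since $\tilde\Theta$ and $t_*$ are arbitrary, Theorem \ref{thm2} is proved. \qed

\section{Proof of Theorem \ref{thm1}}

\emph{Existence.}
As in \cite{HW}, we truncate the half-space by a specular wall at $x=d$. Equivalently, we reflect the datum across $x=d$ and solve on $(0,2d)$ with two diffusive walls. Item (5) of Appendix \ref{APP} gives a solution $F^d$ with this symmetry.

The local results of Section 2.2 apply to $F^d$. Its $H$-theorem relative to $\mu$, together with \eqref{sbal} tested against the symmetric extension of $\Theta-1$, gives \eqref{ball} on $(0,d)$ once $d$ is large. Hence the bounds of Lemma \ref{lem6} hold uniformly for large $d$. So does \eqref{tail}, when $d\gg\ell$.

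By the stability theorem, a subsequence of $F^d$ converges weakly to a renormalized solution satisfying Definition \ref{def}(i)--(iii). The measure $\fm$ collects the limit of $\fm^d$ and the defect of $\int v_3^2F^ddv$. The mass coordinates converge locally uniformly. Lower semicontinuity in \eqref{ball} then gives, for a.e.\ $t\le t_*$,
\[
\cF_{\Theta_\ell}(t)+\tfrac12|\fm(t)|+\int_0^t\!\!\int\Theta_\ell D\le\cF_{\Theta_\ell}(0)+C\ell^{-1/2}.
\]
Letting $\ell\to\infty$ proves (iv).

\smallskip
\emph{Asymptotics.}
Let $F$ be any entropy solution, and put $F^\e(t,x,v)=F(t/\e,x/\e,v)$. This is an entropy solution of \eqref{BE}, and
\[
H(F^\e(0)|M_{\theta_\infty})=\e H(F_0|M_{\theta_\infty})\to0 .
\]
So Theorem \ref{thm2} applies with $\theta_0\equiv\theta_\infty$. By uniqueness, the solution of \eqref{heat} is $\vartheta(m/\sqrt t)$, where $\vartheta$ solves \eqref{ode}. At slow time $1$ the conclusion is
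\[
\e H\big(F(\e^{-2})\,\big|\,M_{\bar\theta(\e x)}\big)\to0,
\]
which is \eqref{main}.

Finally let $\Xi^\e=\mathbf 1_{\{|v|<R\}}\min\{|F^\e-\mu|,1\}$, and put $U^\e(x)=\fint_0^{1/\e}\int|v_3|\,\Xi^\e\,dvdt$. The bound \eqref{tr} holds for $\Xi^\e$. Multiply its equation by $\operatorname{sgn}v_3$, and use Lemma \ref{lem6} and \eqref{ent}. We find that the variation of $U^\e$ on $(0,\delta)$ tends to zero when $\e\to0$ and then $\delta\to0$.

The mean of $U^\e$ on $(0,\delta)$ tends to zero in the same limit, by Theorem \ref{thm2} and $\bar\theta(0)=1$. Hence $\sup_{x<\e R}U^\e\to0$. Since $\Xi^\e\le1$, the factor $|v_3|$ can be removed. This proves \eqref{wall}. \qed

\appendix
\section{Known results used in the proofs}\label{APP}

\noindent(1) \emph{Entropy inequalities.} Let $\theta,\theta'$ lie in a compact subset of $(0,\infty)$, and let $h=h(f|M_\theta)$. Young's inequality for $y\log y$ gives, for $\eta>0$ and large $K$,
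\begin{equation}\label{ent}
\begin{gathered}
\int\lv^2|f-M_\theta|\,dv\le C(h+\sqrt h),\qquad\int\lv f\,dv\le\eta h+C_\eta,\\
\int(f-K\lv^{-5})_+\,dv\le\frac{Ch}{\log K},\qquad1\le C(\rho+h).
\end{gathered}
\end{equation}
The first bound implies
\begin{equation}\label{tri}
h(f|M_{\theta'})\le C\big(h+|\theta-\theta'|^2\big).
\end{equation}

\noindent(2) \emph{The collision operator.} For $g\ge0$, the integral $\int gg_*g'g'_*\,d\pi$ is a constant multiple of $\|\int e^{i(y\cdot v+t|v|^2)}g\,dv\|^4_{L^4(\R^{1+3})}$; compare \cite{Ca}. Interpolation between the $L^2\to L^{10/3}$ estimate of Strichartz \cite{St} and the trivial $L^1\to L^\infty$ estimate gives
\begin{equation}\label{Str}
\int gg_*g'g'_*\,d\pi\le C\|g\|_{L^{12/7}}^4 .
\end{equation}
For $f$ supported in $\{|v|\le K\}$ one has \cite{Li,BD}
\begin{equation}\label{gain}
\|Q_+(f,f)\|_{H^1}\le C_K\|f\|_{L^2}^2 .
\end{equation}
A nonzero integrable density with $D=0$ is a Maxwellian \cite{Li}. The operator $\FL$ is symmetric, its kernel is $\sqrt\mu\operatorname{span}\{1,v,|v|^2\}$, and $(\FL k,k)\simeq\|k\|_*^2$ for $k\perp\ker\FL$ \cite{BCN}. By rotation invariance, $\FL^{-1}\cB$ has the form $v_3\gamma(|v|)$.

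\smallskip
\noindent(3) \emph{Velocity averaging} \cite{GLPS,GSR2}. If $F^n$ is locally uniformly integrable and $\cT F^n$ is bounded in $L^1_{\rm loc}$, then $\int\varphi F^ndv$ is precompact in $L^1_{\rm loc}$ for $\varphi\in C_c(\R^3)$. Under an energy bound this extends to continuous $\varphi$ with $|\varphi|\le C\lv$.

\smallskip
\noindent(4) \emph{The heat equation} \cite{Va}. Problem \eqref{heat} has exactly one weak solution which is bounded between positive constants and satisfies $\theta-\Theta_1\in L^2(0,t_*;H^1_0)$ for all $t_*$. Moreover $\theta-\Theta_1\in C_tL^2_m$. Uniqueness follows by testing the difference of two solutions with $\int_t^{t_*}(\sqrt{\theta_1}-\sqrt{\theta_2})\,dt'$.

\smallskip
\noindent(5) \emph{Renormalized solutions} \cite{DL,Mi}; see also \cite[Theorem 4.1]{BGP}. With diffusive walls at temperature $1$, every datum of finite mass, energy and entropy generates a global renormalized solution in $C_tL^1$. It satisfies the boundary condition, the continuity equation with zero wall flux, and the $H$-theorem relative to $\mu$. The construction applies without change to a slab, and it preserves planar and reflection symmetry.

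The approximate solutions conserve momentum. As in \cite{LM}, the limit therefore satisfies Definition \ref{def}(iii), and $\frac12|\fm|$ may be added to the left side of the $H$-theorem. Under local bounds on mass, energy, entropy and entropy production, including the production at the wall, weak limits of such solutions are renormalized solutions and satisfy the boundary condition. The production at the wall is a further nonnegative term in the $H$-theorem. It may be kept in \eqref{ball}, and then it is bounded by the proof of Lemma \ref{lem6}.

\end{document}
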